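\documentclass[12pt,twoside]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{innercustomthm}{Theorem}
\newenvironment{customtheorem}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\ZZ{{\widehat{\mathbb Z}}}
\def\Aut{\operatorname{Aut}}\def\Out{\operatorname{Out}}\def\Inn{\operatorname{Inn}}
\def\Lk{\operatorname{Lk}}\def\lk{\operatorname{lk}}
\def\SL{\operatorname{SL}}\def\PSL{\operatorname{PSL}}\def\PGL{\operatorname{PGL}}
\def\GT{\widehat{\operatorname{GT}}}
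\def\G{{\Gamma}}\def\hG{{\widehat\Gamma}}\def\kG{{\check\Gamma}}\def\tG{{\widetilde\Gamma}}
\def\hC{{\widehat C}}\def\kC{{\check C}}\def\tC{{\widetilde C}}\def\hF{{\widehat F}}
\def\s{{\sigma}}\def\ssm{\smallsetminus}\def\ol{\overline}\def\wh{\widehat}
\def\co{\colon\thinspace}

\begin{document}

\title{Rigidity of profinite pants and curve complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the pants graph of a surface remains rigid after full profinite completion, in every
genus and without assuming the congruence subgroup property. More generally, for all completions
between the profinite and the procongruence one, a continuous locally injective map between two
completed pants graphs comes, up to translation, from an embedding of surfaces. The same method shows
that the automorphisms of the profinite curve complex normalize the profinite mapping class group.
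Together with a theorem of Boggi, this identifies the quotient with the Grothendieck-Teichm\"uller group.
\bigskip

\noindent{\bf AMS Math Classification:} 20E18, 57K20, 14G32, 20F65.
\end{abstract}

\maketitle

\section{Introduction}
Throughout, $S=S_{g,n}$ is a connected orientable surface of genus $g$ with $n$ punctures and negative
Euler characteristic, and $d(S)=3g-3+n$ is its modular dimension. We write $\G^\pm(S)$ for its extended
mapping class group, $\G(S)$ for the orientation preserving subgroup and $Z(S)$ for the center of $\G(S)$.
When $d(S)>1$, this center has order $2$ for $S=S_{1,2},S_2$ and is trivial otherwise.

Two complexes attached to $S$ are known to have no symmetries other than mapping classes, apart from
a few small surfaces. For the curve complex $C(S)$, this is due to Ivanov, Korkmaz and Luo
(cf.\ \cite{I}, \cite{K}, \cite{Luo}) and, for the pants graph $C_P(S)$, to Margalit (cf.\ \cite{M}).
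Aramayona then classified all locally injective maps between pants graphs (cf.\ \cite{Ar}).

The profinite completion $\hG(S)$ of $\G(S)$ is the geometric \'etale fundamental group of the moduli stack
of curves. It acts on completions $\hC(S)$ and $\hC_P(S)$ of the two complexes, and the study of their
automorphisms goes back to an unfinished project of Boggi and Lochak (cf.\ \cite{BL}). The obstacle is that
little is known about centralizers of Dehn twists in $\hG(S)$. Later work has therefore dealt with the
\emph{procongruence} completion $\kG(S)$, that is, the image of $\hG(S)$ in $\Out(\wh{\pi_1(S)})$, and with the
corresponding complexes $\kC(S)$ and $\kC_P(S)$. The \emph{congruence kernel} $\ker(\hG(S)\to\kG(S))$ is
trivial for $g\leq 2$ (cf.\ \cite{As}, \cite{B1}). For $g\geq 3$, its triviality is an open problem.

The main theorem of Boggi and Funar in \cite{BF1} is an exact sequence
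\[1\to\Inn(\kG(S))\to\Aut(\kC_P(S))\to\prod_{O(S)}\{\pm1\},\]
for $d(S)>1$ and $S\neq S_{1,2}$, where $O(S)$ is the set of topological types of multicurves with $d(S)-1$
components. In \cite{BF2}, they sharpened it to an isomorphism $\Inn(\kG^\pm(S))\cong\Aut(\kC_P(S))$.
A related theorem of Lochak (Theorem~7.1 in \cite{L1}) concerns a more structured object, the system of
orbifold quotients of the $2$-dimensional pants complex by congruence subgroups (cf.\ the discussion in
the introduction of \cite{BF2}).

We extend the theorem of \cite{BF2} in two directions: from the procongruence to the full profinite
completion, and from automorphisms to maps between the graphs of different surfaces. Call
$\tG^\pm(S)=\hG^\pm(S)/N$ an \emph{admissible completion} if $N$ is a closed normal subgroup of $\hG^\pm(S)$
contained in the congruence kernel. We put $\tG(S)=\hG(S)/N$ and denote the associated complexes by
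$\tC(S)$ and $\tC_P(S)$. The two extreme choices of $N$ give the profinite and the procongruence completion.
Automorphisms of profinite objects are always continuous. Our main result is:

\begin{customtheorem}{A}
Let $S$ and $S'$ have modular dimension $>1$ and fix an admissible completion for each of them.
\begin{enumerate}
\item Let $\Phi\co\tC_P(S')\to\tC_P(S)$ be a continuous locally injective simplicial map. There are an
element $u\in\tG(S)$, a $\pi_1$-injective embedding $j\co S'\to S$ and a multicurve $Q$ on $S$ such that
$\Phi(v)=u\cdot(j(v)\cup Q)$, for all pants decompositions $v$ of $S'$.
\item Every continuous locally injective simplicial self-map of $\tC_P(S)$ is an automorphism, and
$\Aut(\tC_P(S))\cong\tG^\pm(S)/Z(S)$. In particular, in every genus, there is a short exact sequence:
\[1\to\hG(S)/Z(S)\to\Aut(\hC_P(S))\to\{\pm1\}\to1.\]
\end{enumerate}
\end{customtheorem}

To our knowledge, (i) is new for all completions, even in genus $0$. For the procongruence completion,
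the formula for the automorphism group in (ii) is that of \cite{BF2}. Our proof does not use the rigidity
theorems of \cite{BF1} and \cite{BF2}.

The completed curve complexes have many more automorphisms, since the absolute Galois group of $\Q$ acts
on $\hC(S)$ and $\kC(S)$. Let $\Aut^\ast(\kG(S))$ be the group of automorphisms of $\kG(S)$ which permute the
stabilizers of the vertices of $\kC(S)$, and $\Out^\ast(\kG(S))$ its quotient by inner automorphisms.
In \cite{BF1}, a homomorphism $\check\Theta\co\Aut^\ast(\kG(S))\to\Aut(\kC(S))$ is constructed and the
question of its surjectivity is raised. We prove:

\begin{customtheorem}{B}
Let $d(S)>1$ and $S\neq S_{1,2},S_2$. For every admissible completion, $\tG(S)$ is a normal subgroup of
$\Aut(\tC(S))$. In particular, $\check\Theta$ is an isomorphism.
\end{customtheorem}

The two excluded surfaces have the same completed curve complexes as $S_{0,5}$ and $S_{0,6}$.
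Let $\GT$ be the profinite Grothendieck-Teichm\"uller group. Our last result is:

\begin{customtheorem}{C}
Let $S$ be as in Theorem~B.
\begin{enumerate}
\item Every automorphism of $\kC(S)$ lifts to an automorphism of $\hC(S)$, uniquely up to the congruence kernel.
\item Every automorphism of $\hC(S)$ is such a lift, and there is a short exact sequence:
\[1\to\hG(S)\to\Aut(\hC(S))\to\GT\to1.\]
\end{enumerate}
\end{customtheorem}

Item (ii) relies on the computation of $\Out^\ast(\kG(S))$ in Boggi's preprint \cite{B3}, which we recall
as Theorem~\ref{boggiGT}. Nothing else in the paper depends on that preprint. For punctured spheres, the exact
sequence is due to Lochak (cf.\ \cite{L2}). His paper also considers procongruence completions, and we claim
no priority for that case of Theorem~B. The point of Theorems~B and~C is that they hold for $\hC(S)$ in genus
$\geq3$, whatever the congruence kernel is. We neither determine this kernel nor decide whether all
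automorphisms of $\kG(S)$ lie in $\Aut^\ast(\kG(S))$.

The idea of the proofs is to regard $\tC(S)$ as a union of translates of $C(S)$, which we call
\emph{leaves}, and to show that a map from a discrete complex which starts in a leaf cannot leave it.
We can then apply the discrete rigidity theorems. The restricted map need not be continuous or equivariant,
so it can be projected to $\kC(S)$ and studied there. This is how centralizers in $\hG(S)$ are avoided.

The paper is organized as follows. Section~\ref{definitions} sets up the completions and states the results
that we quote. Section~\ref{lowdim} treats modular dimensions $1$ and $2$. There, pentagons are studied by
filling in punctures, in the way the $2$-cycle relation is derived from the pentagon relation in
Grothendieck-Teichm\"uller theory (cf.\ \cite{F}). Section~\ref{galleries} contains the general rigidity
statement, Theorem~\ref{leaftheorem}. Its reduction to short cycles is modeled on \cite{M} and \cite{Ar}.
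Theorem~A is proved in Section~\ref{pants}, and Theorems~B and~C in Section~\ref{curves}.

\section{Definitions}\label{definitions}

\subsection{The discrete complexes}
When $S$ is fixed, we write $d$, $\G$, $C$ for $d(S)$, $\G(S)$, $C(S)$, and similarly for the completions.
A \emph{curve} is an isotopy class of essential nonperipheral simple closed curves. We regard $C$ as the set of
multicurves, the empty one included, ordered by inclusion. A \emph{facet} has $d$ vertices and a \emph{ridge}
has $d-1$. The link of $\rho$ in $C$ is denoted by $\lk(\rho)$. For a ridge $\rho$, we identify it with the set of
facets containing $\rho$. We write $\tau_a$ for the Dehn twist about a curve $a$, $\G_\s$ for the stabilizer of a
multicurve $\s$ and $\G^0_\s$ for the finite index subgroup which fixes each curve of $\s$.

The vertices of $C_P(S)$ are the facets. Two of them are adjacent if they share a ridge and the two
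remaining curves intersect minimally: once if they fill a one-holed torus, twice if they fill a four-holed sphere.
The facets containing a given multicurve span a connected subgraph (cf.\ \cite{HLS}). For a ridge, this subgraph
is a copy of the Farey graph $F$. A simplicial map of graphs is required to send edges to edges. It is
\emph{locally injective} if it is injective on the set of neighbors of each vertex.

\begin{theorem}\label{discrete}
Let $d(S),d(S')>1$.
\begin{enumerate}
\item \emph{(\cite{I}, \cite{K}, \cite{Luo})} If $S\neq S_{1,2}$, every automorphism of $C(S)$ is induced by
an element of $\G^\pm(S)$.
\item \emph{(\cite{M})} The homomorphism $\G^\pm(S)\to\Aut(C_P(S))$ is onto, with kernel $Z(S)$.
\item \emph{(\cite{Ar})} Every locally injective simplicial map $C_P(S')\to C_P(S)$ has the form
$v\mapsto j(v)\cup Q$, for a $\pi_1$-injective embedding $j\co S'\to S$ and a multicurve $Q$ on $S$.
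\item \emph{(\cite{HLS})} The graph $C_P(S)$ becomes simply connected after attaching $2$-cells along
closed paths, each of which consists of facets with $d-2$ curves in common.
\end{enumerate}
\end{theorem}

\subsection{Completions}
Fix an admissible completion. The group $\G^\pm$ embeds in $\tG^\pm$, and a bar denotes closure in this group.
Let $\pi\co\tG\to\kG$ be the projection and $K$ its kernel. We put $\tC=\varprojlim C/U$, where $U$ runs over
the intersections of $\G$ with the open normal subgroups of $\tG^\pm$. Thus each of the finitely many orbits
$\G/\G_\s$ of $C$ is replaced by $\tG/\ol{\G_\s}$. We have $\kC=\tC/K$, and the quotient map is also denoted by $\pi$.

All that we need about the congruence topology is the following theorem of Boggi.

\begin{theorem}\label{input}\leavevmode
\begin{enumerate}
\item The map $C\to\kC$ is injective, and a simplex of $\kC$ is determined by its set of vertices.
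\item If the multicurve $\rho$ has at least $d-2$ curves, the closure of $\G_\rho$ in $\kG$ is the full
profinite completion of $\G_\rho$.
\end{enumerate}
\end{theorem}

\begin{proof}
Item (i) is Proposition~3.3 and Theorem~4.2 in \cite{B2} (cf.\ Theorem~4.5 in \cite{BF1}).
For (ii), we use Theorem~4.5 in \cite{B2}, in the form of Corollary~4.9 and Theorem~4.10 in \cite{BF1}.
The subgroup of $\G_\rho$ which fixes each curve of $\rho$ with its orientation is open in $\G_\rho$ for the
congruence topology. Its closure is an extension, by the profinite completion of the twist group of $\rho$,
of an open subgroup of $\prod_i\kG(S_i)$, where the $S_i$ are the components of $S\ssm\rho$.
Here $d(S_i)\leq2$, so that $S_i$ has genus $\leq1$ and $\kG(S_i)=\hG(S_i)$ by \cite{As}. The claim
follows from the right exactness of profinite completion.
\end{proof}

In particular, $C$ is a dense subset of $\tC$. Its elements will be called \emph{discrete}.
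We order $\tC$ by declaring that $u\rho$ is a face of $u\s$, whenever $\rho\subseteq\s$ in $C$ and $u\in\tG$.
The description of the orbits gives:
\begin{equation}\label{basic}
\text{if $\s$ and $u\s$ are both discrete, with $u\in\tG$, then $u\in\G\cdot\ol{\G^0_\s}$.}
\end{equation}
It follows from \eqref{basic} that the faces of a discrete simplex are its usual faces. Hence, $\pi$ maps the
faces of any simplex bijectively onto those of its image. It also follows that the simplices containing a
discrete $\rho$ form the completion of the $\G_\rho$-set $\{\s\in C\mid\s\supseteq\rho\}$ with respect to
$\ol{\G_\rho}$.

We do not assume that simplices of $\tC$ are determined by their vertices. An \emph{automorphism} of $\tC$ is
a homeomorphism which is an isomorphism of ordered sets. For $\kC$, this is the usual notion.

The graph $\tC_P(S)$ has for vertices the facets of $\tC$ and for edges the $\tG$-translates of the edges of
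$C_P(S)$. For $S=S_{1,1}$, this is the \emph{profinite Farey graph} $\hF$. Proposition~\ref{links} and
Lemma~\ref{farey} below show that the inverse limit of the finite quotients of $C_P(S)$ has no multiple
edges, so that it agrees with $\tC_P(S)$.

\subsection{Leaves and links}
If $\rho$ is a ridge of $\tC$, we let $\Lk(\rho)$ be the set of facets containing $\rho$. If $\rho$ has $d-2$
vertices, we let $\Lk(\rho)$ be the graph whose vertices and edges are the ridges and the facets containing $\rho$.

\begin{definition}
A \emph{leaf} of $\tC$ is a translate $uC$, with $u\in\tG$. A \emph{leaf} of $\Lk(\rho)$ is the intersection
of $\Lk(\rho)$ with a leaf which contains $\rho$. The leaves of $\hF$ are the translates of $F$.
\end{definition}

By \eqref{basic}, for $\rho$ discrete, the leaves of $\Lk(\rho)$ are the $\ol{\G_\rho}$-translates of the
\emph{discrete leaf} $\lk(\rho)$.

\begin{proposition}\label{links}
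Let $\rho\in\tC$ have at least $d-2$ vertices.
\begin{enumerate}
\item The stabilizer of $\rho$ in $K$ is trivial, and $\pi$ maps the simplices containing $\rho$ bijectively
onto those containing $\pi(\rho)$.
\item Two distinct facets of $\tC$ have at most one ridge in common.
\item If $\rho$ is a ridge, $\Lk(\rho)$ spans a subgraph of $\tC_P(S)$ isomorphic to $\hF$. If $\rho$ has $d-2$
vertices, $\Lk(\rho)$ is either bipartite or isomorphic to $\hC(S_{0,5})$. These isomorphisms can be chosen
to match leaves with leaves and, for $\rho$ discrete, the discrete leaves with each other.
\end{enumerate}
\end{proposition}

\begin{proof}
We can assume that $\rho$ is discrete. By (ii) of Theorem~\ref{input}, both epimorphisms
$\wh{\G_\rho}\to\ol{\G_\rho}\to\pi(\ol{\G_\rho})$ are isomorphisms. So, for every admissible completion, the
simplices containing $\rho$ form the full profinite completion of the $\G_\rho$-set of multicurves containing
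$\rho$. This proves (i).

If the facets $v\neq w$ share a ridge $\s$, then $\pi(v)\neq\pi(w)$, by (i). Therefore,
$\pi(\s)=\pi(v)\cap\pi(w)$, and this determines the face $\s$ of $v$. This proves (ii).

Let $Y$ be the union of the components of $S\ssm\rho$ which are not pairs of pants. Then $\lk(\rho)=C(Y)$, and
$\G_\rho$ acts on it through a finite index subgroup of the image of $\G(Y)$. Passing to a finite index subgroup
changes neither the profinite completion of a set with an action nor the family of translates of that set.
Hence, $\Lk(\rho)$ is $\hC(Y)$ with its leaves. If $\rho$ is a ridge, then $C_P(Y)=F$ and, by (ii) and
\eqref{basic}, the edges of $\tC_P(S)$ with both ends in $\Lk(\rho)$ are the $\ol{\G_\rho}$-translates of the
edges of $F$. Suppose that $\rho$ has $d-2$ vertices. If $Y$ is disconnected, $C(Y)$ is a complete bipartite
graph, and its completion is bipartite. Otherwise, $Y=S_{0,5}$ or $S_{1,2}$. In the latter case, there is an
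isomorphism $C(S_{1,2})\cong C(S_{0,5})$ under which $\G(S_{1,2})$ acts through a subgroup of index $5$ of
$\G(S_{0,5})$ (cf.\ Section~1 and Lemma~2.1 in \cite{Luo}).
\end{proof}

\section{Rigidity in modular dimensions one and two}\label{lowdim}

\subsection{The profinite Farey graph}
The vertices of $F$ are the primitive vectors of $\Z^2$ up to sign, and two of them are adjacent when their
determinant is $\pm1$. Put $\infty=\pm(1,0)$ and $0=\pm(0,1)$. The stabilizer of $\infty$ in $\PSL_2(\Z)$ is
generated by $T\co(p,q)\mapsto(p+q,q)$. So the vertex set of $\hF$ is $\wh{\PSL_2(\Z)}/T^\ZZ$. It has an
equivariant map to $\ZZ^2/\{\pm1\}$, on which $\wh{\PSL_2(\Z)}$ acts through $\SL_2(\ZZ)/\{\pm1\}$.
Here, $\{\pm1\}$ is a group of order $2$, so that adjacent vertices of $\hF$ have determinant $1$ or $-1$.

\begin{lemma}\label{farey}\leavevmode
\begin{enumerate}
\item The leaves through $\infty$ are the $T^tF$, for $t\in\ZZ$. If $t\notin\Z$, the only common vertex of
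$F$ and $T^tF$ is $\infty$. Hence, two leaves with two common vertices are equal.
\item The neighbors of $\infty$ are the vertices $T^t0$, for $t\in\ZZ$, and these are pairwise distinct.
Every edge of $\hF$ lies in a unique leaf and in exactly two triangles, both contained in that leaf.
\item The only vertex of $\hF$ fixed by $T^2$ is $\infty$.
\item The image of a simplicial map $F\to\hF$ lies in a leaf. If the map is locally injective, it is an
isomorphism onto this leaf.
\end{enumerate}
\end{lemma}

\begin{proof}
(i): The first claim holds because $\PSL_2(\Z)$ is transitive on the vertices of $F$. If $T^t$ sends a vertex
$\pm(p,q)$ of $F$, with $q\neq0$, to a vertex of $F$, then $tq\in\Z$. Since $\ZZ/\Z$ is torsion free, $t\in\Z$.
\smallskip

\noindent
(ii): The group $\PSL_2(\Z)$ is transitive on oriented edges. So the neighbors of $\infty$ are the $T^t0$.
Their images $\pm(t,1)$ are distinct, and $T^t0$ can be adjacent to $0$ only if $t=\pm1$. Thus the triangles on the
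edge $\{\infty,0\}$ are the two triangles of $F$. The uniqueness of the leaf follows from (i).
\smallskip

\noindent
(iii): The level $2$ subgroup of $\PSL_2(\Z)$ is free on two generators $x=T^2$ and $y$. It has three orbits of
vertices, with stabilizers generated by $x$, $y$ and $xy$. Let $H$ be its profinite completion. Abelianizing, we
see that $x$ is not conjugate in $H$ to an element of $y^\ZZ$ or $(xy)^\ZZ$. So a vertex fixed by $x$ has the form
$u\infty$, with $u\in H$ and $u^{-1}xu\in x^\ZZ$. A factor of a free profinite product is malnormal
(cf.\ Theorem~9.1.12 in \cite{RZ}). Hence, $u\in x^\ZZ$.
\smallskip

\noindent
(iv): Any two triangles of $F$ are joined by a chain of triangles in which consecutive ones share an edge.
So the first claim follows from (ii). A locally injective map sends the two triangles on an edge to the two
triangles on its image. It therefore coincides with the isomorphism onto the leaf which agrees with it on one triangle.
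\end{proof}

\subsection{Dehn twists}
Let $a$ be a curve on $S$. For $t\in\ZZ$, the element $\tau_a^t$ fixes all discrete simplices containing $a$
and hence, by density, all simplices of $\tC$ containing $a$. If $v$ is a discrete facet containing $a$, we can
identify $\Lk(v\ssm a)$ with $\hF$ so that $v=\infty$. Then $\tau_a$ acts as $T^{\pm1}$ or $T^{\pm2}$.

\begin{lemma}\label{twists}\leavevmode
\begin{enumerate}
\item Let $v$ be a discrete facet and $a\in v$. The group $\tau_a^\ZZ$ permutes transitively the leaves of
$\Lk(v\ssm a)$ through $v$, and acts trivially on the links of the other ridges of $v$.
\item If $u\in\tG^\pm$ and $uC\subseteq C$, then $u\in\G^\pm$.
\item A simplex of $\kC$ whose vertices are discrete is discrete.
\item If $\s\cup\{a\}$ and $\s\cup\{b\}$ are distinct facets of $\kC$, no simplex of $\kC$ contains both $a$ and $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
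(i): This follows from (i) of Lemma~\ref{farey}, since $\ZZ=2\ZZ+\Z$ and the other ridges of $v$ contain $a$.
\smallskip

\noindent
(ii): Let $v$ be a discrete facet. The twists about its curves generate a finite index subgroup of $\G_v$.
By \eqref{basic}, after multiplying $u$ by an element of $\G^\pm$, we have $u=\prod_{a\in v}\tau_a^{t_a}$, with
$t_a\in\ZZ$. This element maps $\lk(v\ssm a)$ into itself. By (i) of Lemma~\ref{farey}, $2t_a\in\Z$, and so $t_a\in\Z$.
\smallskip

\noindent
(iii): If $a$ and $b$ are two vertices of the simplex, then $\tau_a$ fixes $b$. So $a$ and $b$ are disjoint.
The vertices thus form a multicurve, which is the given simplex by (i) of Theorem~\ref{input}.
\smallskip

\noindent
(iv): We can assume that $\s\cup\{a\}$ is discrete. If some simplex contained $a$ and $b$, the twist $\tau_a$
would fix $b$ and then the facet $\s\cup\{b\}$. This contradicts (iii) of Lemma~\ref{farey}.
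\end{proof}

\subsection{Pentagons}
In the rest of this section, $Y=S_{0,5}$, so that $\hC(Y)=\kC(Y)$ is a graph. We identify the link
$\Lk(c)\cong\hF$ of a vertex $c$ with the set of its neighbors.

A curve $c$ on $Y$ bounds a disc with two punctures. Let $t(c)$ be this pair of punctures. The function $t$ is
invariant under the pure mapping class group, so it extends continuously to the vertices of $\hC(Y)$, and adjacent
vertices have disjoint pairs. For a puncture $k$, let $Y_k$ be the four-punctured sphere obtained by filling in $k$.
A curve $c$ with $k\notin t(c)$ defines a curve $p_k(c)$ on $Y_k$. The map $p_k$ is equivariant for the pure
mapping class groups. So it extends to a continuous equivariant map from the set of vertices $c$ of $\hC(Y)$
with $k\notin t(c)$ to $\hC_P(Y_k)=\hF$. It has two properties:
\begin{itemize}
\item[(P1)] If $a$ and $b$ are adjacent and $k\notin t(a)\cup t(b)$, then $p_k(a)=p_k(b)$.
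\item[(P2)] If $k\in t(c)$, then $p_k$ restricts to a bijection $\Lk(c)\to\hF$ which matches leaves with
leaves. If $c$ is discrete, it maps $\lk(c)$ onto $F$.
\end{itemize}
By equivariance, it is enough to check them when the edge $\{a,b\}$, respectively the vertex $c$, is discrete.
Then (P1) says that disjoint curves on $Y_k$ are isotopic. In (P2), the four-holed sphere bounded by $c$ is the
complement in $Y_k$ of a once-punctured disc, and $p_k$ is the identification given by Proposition~\ref{links}.

A \emph{pentagon} is a sequence of vertices $(c_i)_{i\in\Z/5}$ such that $c_i$ is adjacent to $c_{i+1}$, for all $i$.

\begin{lemma}\label{pentagon}
Let $(c_i)$ be a pentagon in $\hC(Y)$. Then the $c_i$ are pairwise distinct and:
\begin{enumerate}
\item If $c_{i-1}$ and $c_{i+1}$ are discrete, so is $c_i$.
\item If, for some $i$, the vertices $c_{i-1}$ and $c_{i+1}$ lie in the same leaf of $\Lk(c_i)$, then, for
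all $i$, they are adjacent in $\Lk(c_i)\cong\hF$.
\end{enumerate}
\end{lemma}

\begin{proof}
If we had $t(c_0)=t(c_2)$, the pairs $t(c_2),t(c_3),t(c_4)$ would be pairwise disjoint, which is impossible with five
punctures. So $t(c_0)$ and $t(c_2)$ are distinct pairs in the complement of $t(c_1)$, and they share exactly one
puncture $k$. By cyclic symmetry, the $c_i$ are distinct. The puncture $k$ lies in none of $t(c_1),t(c_3),t(c_4)$.
By (P1), we then have:
\begin{equation}\label{forget}
p_k(c_3)=p_k(c_4).
\end{equation}
If $c_0$ and $c_3$ are discrete, \eqref{forget} and (P2), applied to $\Lk(c_0)$, show that $c_4$ is discrete.
Up to a cyclic shift, this is (i).

By \eqref{forget}, the pairs $\{c_4,c_1\}\subset\Lk(c_0)$ and $\{c_3,c_1\}\subset\Lk(c_2)$ have the same image
under $p_k$. By (P2), the first lies in a leaf if and only if the second does. Since $2$ generates $\Z/5$, the
hypothesis of (ii) then holds for all $i$. After a translation, we can assume that $c_0,c_1,c_2$ are discrete.
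By (i) of Lemma~\ref{twists}, an element of $\tau_{c_1}^\ZZ$ carries the leaf of $\Lk(c_2)$ through $c_1$ and $c_3$
to the discrete one, and it fixes $c_0,c_1,c_2$. So we can assume that $c_3$ is discrete as well. By (i), so is $c_4$.

We now have five distinct curves on $Y$ such that consecutive ones are disjoint, by (iii) of Lemma~\ref{twists}.
The others intersect, because their pairs of punctures share exactly one element. By Lemma~4.2 in \cite{Luo}, in
such a configuration the intersecting curves meet exactly twice. This proves (ii).
\end{proof}

Let us call \emph{corner} a path $(c_0,c_1,c_2)$ in $C(Y)$ such that $c_0$ and $c_2$ meet twice. Corners
correspond to the edges of $C_P(Y)$. We will use the following fact:
\begin{itemize}
\item[(P3)] If $(c_0,c_1,c_2)$ and $(c_1,c_2,c_3)$ are corners, there is a curve $c_4$ such that $(c_i)$ is a
pentagon. In particular, every corner lies in a pentagon.
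\end{itemize}
Indeed, the five curves which surround the pairs of consecutive punctures on an equator form a pentagon all of whose
paths of length two are corners. The group $\G(Y)$ is transitive on oriented edges $(c_1,c_2)$ of $C(Y)$.
The half twist about $c_2$ fixes $\lk(c_2)$ and acts on $\lk(c_1)$ as $T^{\pm1}$, so its powers permute
transitively the choices of $c_0$. The same holds for $c_1$ and the choices of $c_3$.

\begin{proposition}\label{fiveholed}
Let $h\co C(Y)\to\hC(Y)$ be a simplicial map such that $h(\lk(c))$ lies in a leaf of $\Lk(h(c))$, for some curve $c$.
\begin{enumerate}
\item The same then holds for every curve $c$.
\item If there is an edge $\{a,b\}$ of $C(Y)$ such that $h(\lk(a))$ and $h(\lk(b))$ consist of discrete
vertices, then $h(C(Y))\subseteq C(Y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i): Say that a corner $(c_0,c_1,c_2)$ is \emph{good} if $h(c_0)$ and $h(c_2)$ lie in the same leaf of $\Lk(h(c_1))$.
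Consider two edges of $C_P(Y)$ which have a common vertex and lie in different Farey subgraphs. By (P3) and (ii) of
Lemma~\ref{pentagon}, if one is good, so is the other. Every vertex of $C_P(Y)$ lies in two Farey subgraphs.
Hence, if one edge at a vertex is good, all of them are. Since $C_P(Y)$ is connected and a good corner exists,
all corners are good. By (P3) and (ii) of Lemma~\ref{pentagon} again, $h$ restricts to a simplicial map from
$\lk(c)\cong F$ to $\Lk(h(c))\cong\hF$, for every $c$. We conclude by (iv) of Lemma~\ref{farey}.
\smallskip

\noindent
(ii): Suppose that the edge $\{c_1,c_2\}$ has the property required of $\{a,b\}$, and let $(c_1,c_2,c_3)$ be a corner.
Complete it to a pentagon $(c_i)$. The vertices $h(c_0),\dots,h(c_3)$ are discrete. By (i) of Lemma~\ref{pentagon},
so is $h(c_4)$. The leaf of $\Lk(h(c_3))$ which contains $h(\lk(c_3))$ thus has two distinct discrete vertices,
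$h(c_2)$ and $h(c_4)$. By (i) of Lemma~\ref{farey}, it is the discrete leaf. So $\{c_2,c_3\}$ has the same
property, and the claim follows from the connectedness of $C_P(Y)$.
\end{proof}

\section{Rigidity of gallery maps}\label{galleries}

\subsection{The rigidity theorem}
In this section, $S$ and $S'$ are connected surfaces of modular dimensions $d$ and $d'$, both $>1$.
The following notion covers the maps which arise from both complexes.

\begin{definition}
A \emph{gallery map} from $C(S')$ to $\tC(S)$ is a map $f$ from the facets of $C(S')$ to those of $\tC(S)$ such that:
\begin{enumerate}
\item for every ridge $\s$ of $C(S')$, there is a ridge $f(\s)$ of $\tC(S)$ such that $f$ maps $\lk(\s)$
injectively to $\Lk(f(\s))$;
\item distinct ridges of a facet have distinct images.
\end{enumerate}
\end{definition}

The ridge $f(\s)$ is unique, by (ii) of Proposition~\ref{links}. No continuity is required of $f$.

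\begin{theorem}\label{leaftheorem}
Let $f$ be a gallery map from $C(S')$ to $\tC(S)$. If $f(\lk(\s))$ is contained in a leaf for one ridge $\s$,
then the whole image of $f$ is contained in a leaf.
\end{theorem}

\subsection{Short cycles}
Two lemmas reduce the theorem to modular dimension $2$.

\begin{lemma}\label{cycles}
Let $3\leq k\leq5$ and let $(w_i)_{i\in\Z/k}$ be facets of $\kC(S)$. Suppose that, for all $i$, the facets $w_i$
and $w_{i+1}$ are distinct and share a ridge $\s_i$, with $\s_i\neq\s_{i+1}$. Then $k\geq4$ and
$\bigcap_iw_i$ has exactly $d-2$ vertices.
\end{lemma}

\begin{proof}
Let $d-m$ be the number of vertices of $\bigcap_iw_i$. Since $\s_0\neq\s_1$, we have $m\geq2$. For a vertex $x$
which belongs to some but not all of the $w_i$, put $J(x)=\{i\mid x\in w_i\}$. Then $\sum_x|J(x)|=km$.

In passing from $w_i$ to $w_{i+1}$, one vertex $x$ leaves and one vertex $y$ enters. We have $y\in w_{i+2}$, because
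otherwise $\s_i=w_{i+1}\ssm y=\s_{i+1}$. By (iv) of Lemma~\ref{twists}, $J(x)$ and $J(y)$ are disjoint. In particular,
$x\notin w_{i+2}$. Thus each set $J(x)$, as well as its complement, is a union of cyclic intervals of length $\geq2$.
As $k\leq5$, it is a single interval. So each of these vertices enters exactly once and leaves exactly once.
Summing the inequalities $|J(x)|+|J(y)|\leq k$ over the $k$ steps, we get $2km\leq k^2$. Hence, $m=2$ and $k\geq4$.
\end{proof}

\begin{lemma}\label{ranktwo}
Let $f$ be a gallery map from $C(S')$ to $\kC(S)$ and $\rho'$ a multicurve on $S'$ with $d'-2$ curves. There are a
simplex $\rho$ of $\kC(S)$ with $d-2$ vertices and a simplicial map $h\co\lk(\rho')\to\Lk(\rho)$ such that
$f(\rho'\cup e)=\rho\cup h(e)$, for every edge $e$ of $\lk(\rho')$.
\end{lemma}

\begin{proof}
For a facet $v$ containing $\rho'$, let $\rho(v)$ be the intersection of the images of the two ridges of $v$ which
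contain $\rho'$. It has $d-2$ vertices. The edges of an embedded cycle of length $4$ or $5$ in $\lk(\rho')$ give facets
$v_i$ whose images satisfy the hypotheses of Lemma~\ref{cycles}. Therefore, $\rho(v_i)=\bigcap_lf(v_l)$ does not
depend on $i$.

The graph $\lk(\rho')$ is either complete bipartite or isomorphic to $C(S_{0,5})$. In both cases, any two edges are
joined by a chain of edges in which consecutive ones lie on such a cycle. In the second case, this follows from (P3)
and the connectedness of $C_P(S_{0,5})$. So $\rho(v)$ is a constant $\rho$. We then define $h$ on the vertices of
$\lk(\rho')$ by $f(\rho'\cup\{c\})=\rho\cup\{h(c)\}$.
\end{proof}

If $\lk(\rho')\cong C(S_{0,5})$, then $\Lk(\rho)$ contains a closed path of odd length. By Proposition~\ref{links},
it identifies with $\hC(S_{0,5})$, compatibly with leaves, so that Proposition~\ref{fiveholed} applies to $h$.
When a two-holed torus is involved, these identifications do not preserve the edges of pants graphs. This does
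no harm, since the hypotheses and conclusions of Proposition~\ref{fiveholed} only refer to leaves.

\subsection{Proof of Theorem~\ref{leaftheorem}}
We first assume that $\tC(S)=\kC(S)$.
\smallskip

\noindent
\emph{Step 1: the link of every ridge is mapped into a leaf.} Let $v$ be a facet of $C(S')$ and let $a,b\in v$ be
distinct curves on the boundary of the same pair of pants. They lie in a single component of the complement of
$\rho'=v\ssm\{a,b\}$. So $\lk(\rho')\cong C(S_{0,5})$. By Lemma~\ref{ranktwo} and (i) of Proposition~\ref{fiveholed},
the claim holds for $v\ssm a$ if and only if it holds for $v\ssm b$. Since $S'$ is connected, any two curves of $v$ are
joined by a chain of such pairs. Hence, if the claim holds for one ridge of $v$, it holds for all of them.
As $C_P(S')$ is connected, it holds for every ridge.
\smallskip

\noindent
\emph{Step 2: normalization at one facet.} Call a facet $v$ of $C(S')$ \emph{tame} if $f(\lk(\s))$ consists of
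discrete facets, for every ridge $\s$ of $v$. Fix a facet $v_0$. After a translation, $f(v_0)$ is discrete.
The ridges of $v_0$ are sent to distinct ridges of $f(v_0)$ and, by Step~1, their links are sent into leaves through
$f(v_0)$. By (i) of Lemma~\ref{twists}, a product of profinite powers of twists about the curves of $f(v_0)$ makes all
these leaves discrete. So we can assume that $v_0$ is tame.
\smallskip

\noindent
\emph{Step 3: every facet is tame.} Let $v$ be tame and $\rho'=v\ssm\{a,b\}$, for distinct $a,b\in v$. We claim that
$f$ maps all facets containing $\rho'$ to discrete facets. Let $\rho$ and $h$ be as in Lemma~\ref{ranktwo}.
The simplex $\rho$ is a face of $f(v)$, so it is discrete, and $h$ maps the neighbors of $a$ and $b$ to discrete
vertices. If $\lk(\rho')$ is complete bipartite, these neighbors are all the vertices, and the claim follows from (iii) of
Lemma~\ref{twists}. Otherwise, it follows from (ii) of Proposition~\ref{fiveholed}.

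Now, let $w$ be a facet which shares a ridge with $v$. Every ridge of $w$ contains $d'-2$ curves of $v$.
By the claim, $w$ is tame. Since $C_P(S')$ is connected, the image of $f$ lies in $C(S)$.
\smallskip

\noindent
\emph{Step 4: arbitrary completions.} By (i) of Proposition~\ref{links}, $\pi f$ is a gallery map to $\kC(S)$, and it
satisfies the hypothesis of the theorem. After translating $f$, we can therefore assume that $\pi f$ has discrete values.
Let $f_0(v)\in C(S)\subset\tC(S)$ be the discrete facet over $\pi f(v)$. After a further translation by an element
of $K$, we have $f(v)=f_0(v)$ for some $v$. Let $w$ share a ridge $\s$ with $v$. The ridge $f(\s)$ is discrete,
and both $f(w)$ and $f_0(w)$ contain it. They have the same image under $\pi$, so they are equal, by (i) of
Proposition~\ref{links}. By connectedness, $f=f_0$.\qed

\section{Maps between profinite pants graphs}\label{pants}
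Theorem~A will follow from Theorem~\ref{leaftheorem} and the next lemma, which is where continuity is used.

\begin{lemma}\label{restriction}
Let $\Phi\co\tC_P(S')\to\tC_P(S)$ be a continuous locally injective simplicial map. Its restriction to the discrete
facets is a gallery map which sends the link of every ridge into a leaf.
\end{lemma}

\begin{proof}
Consider a triangle of $\tC_P(S)$. If the ridges of its three edges were distinct, its image in $\kC(S)$ would
contradict Lemma~\ref{cycles}. So two of these ridges coincide, and the triangle lies in the link of a single ridge.

Let $\s$ be a ridge of $C(S')$. The triangles of the Farey graph $\lk(\s)$ are connected through their edges, and an
edge of $\tC_P(S)$ determines its ridge. Hence, $\Phi$ maps $\lk(\s)$ into the link of a single ridge $\Phi(\s)$.
By (iv) of Lemma~\ref{farey}, it maps $\lk(\s)$ isomorphically onto a leaf of $\Lk(\Phi(\s))$.

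It remains to show that distinct ridges $\s_1,\s_2$ of a discrete facet $v$ have distinct images. For a ridge $\s$ of
a facet $w$, let $N(w,\s)$ be the set of neighbors of $w$ in $\Lk(\s)$. By (ii) of Lemma~\ref{farey}, it is a copy of
$\ZZ$, which every leaf through $w$ meets in a coset of $\Z$. So $\Phi$ maps a dense subset of the compact set
$N(v,\s_i)$ onto a dense subset of $N(\Phi(v),\Phi(\s_i))$. By continuity, we have:
\[\Phi(N(v,\s_i))=N(\Phi(v),\Phi(\s_i)),\qquad i=1,2.\]
The sets $N(v,\s_1)$ and $N(v,\s_2)$ are disjoint and $\Phi$ is injective on their union. Therefore,
$\Phi(\s_1)\neq\Phi(\s_2)$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
(i): By Lemma~\ref{restriction} and Theorem~\ref{leaftheorem}, there is $u\in\tG(S)$ such that $u^{-1}\Phi$ maps
discrete facets to discrete facets. An edge of $\tC_P(S)$ with discrete ends lies in the link of a discrete ridge,
and it is an edge of $C_P(S)$, by (i) and (ii) of Lemma~\ref{farey}. So $u^{-1}\Phi$ restricts to a locally injective
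simplicial map $C_P(S')\to C_P(S)$. We conclude by (iii) of Theorem~\ref{discrete}.
\smallskip

\noindent
(ii): For $S'=S$, the multicurve $Q$ is empty and $j$ is isotopic to a homeomorphism. Thus $\Phi$ agrees with an element
of $\tG^\pm(S)$ on the dense subgraph $C_P(S)$, and then everywhere. If $u\in\tG^\pm(S)$ acts trivially on $\tC_P(S)$,
it preserves the set of discrete facets and of their faces. By (ii) of Lemma~\ref{twists}, $u\in\G^\pm(S)$.
By (ii) of Theorem~\ref{discrete} and density, the kernel of the action is then $Z(S)$.
\end{proof}

\section{Automorphisms of the profinite curve complex}\label{curves}
In this section, $d(S)>1$ and $S\neq S_{1,2},S_2$. By Theorem~A, the group $\tG^\pm$ acts faithfully on $\tC$.
We regard it as a compact subgroup of $\Aut(\tC)$, which is a Hausdorff topological group for the compact-open topology.

\subsection{A criterion for an automorphism to be a mapping class}
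For automorphisms of $\kC$ which are already known to come from automorphisms of the procongruence group, a criterion
like the following one, in terms of a single edge of the pants graph, is given in \cite{BF2}.

\begin{proposition}\label{criterion}
If $\phi\in\Aut(\tC)$ maps one leaf of the link of some ridge $\s$ onto a leaf of $\Lk(\phi(\s))$, then $\phi\in\tG^\pm$.
\end{proposition}

\begin{proof}
Composing $\phi$ on the right with an element of $\tG$, we can assume that $\s$ and the given leaf are discrete.
The restriction of $\phi$ to discrete facets is a gallery map. By Theorem~\ref{leaftheorem}, after composing on the left
with an element of $\tG$, we have $\phi(C)\subseteq C$. The leaf $\phi(\lk(\s))$ is then the discrete one, so that
Theorem~\ref{leaftheorem} also applies to $\phi^{-1}$. This gives $C\subseteq\phi^{-1}(C)\subseteq uC$, for some
$u\in\tG$. By (ii) of Lemma~\ref{twists}, $u\in\G$, and so $\phi(C)=C$. By (i) of Theorem~\ref{discrete}, $\phi$ agrees
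with an element of $\G^\pm$ on $C$, and hence on $\tC$.
\end{proof}

\subsection{Proof of Theorem~B}
Let $\phi\in\Aut(\tC)$. Let $x\in\G$ be a Dehn twist or a half twist about a curve $a$. Since $d>1$, there is a ridge
$\s$ containing $a$, and $x$ acts trivially on $\Lk(\s)$. Hence, $\phi x\phi^{-1}$ acts trivially on $\Lk(\phi(\s))$.
By Proposition~\ref{criterion}, it is an element $u$ of $\tG^\pm$.

Let us check that $u\in\tG$. After a conjugation, we can assume that $\phi(\s)$ is discrete. Its stabilizer in $\tG^\pm$
acts on $\Lk(\phi(\s))=\hF$ through the profinite completion of $\PGL_2(\Z)$, and the elements outside $\tG$ have
determinant $-1$ on $\ZZ^2$. A matrix which fixes each of the classes $\pm(1,0)$, $\pm(0,1)$ and $\pm(1,1)$ is plus
or minus the identity. So $u\in\tG$.

Dehn twists and half twists generate $\G$ (cf.\ Corollary~4.15 in \cite{FM}). Therefore,
$\phi\G\phi^{-1}\subseteq\tG$ and, taking closures, $\phi\tG\phi^{-1}\subseteq\tG$. This proves that $\tG$ is normal.

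Now take $\tG=\kG$. By Proposition~7.2 and Theorem~7.3 in \cite{BF1}, the homomorphism $\check\Theta$ is well defined and
injective. The automorphism $\check\Theta(\theta)$ sends a vertex $c$ to the vertex whose stabilizer is $\theta(\kG_c)$.
For $\phi\in\Aut(\kC)$, conjugation by $\phi$ is a continuous automorphism $\theta$ of $\kG$ such that
$\theta(\kG_c)=\kG_{\phi(c)}$, for all $c$. Hence, $\theta\in\Aut^\ast(\kG)$ and $\check\Theta(\theta)=\phi$.\qed

\subsection{Proof of (i) of Theorem~C}
We now take $\tG=\hG$, so that $K$ is the congruence kernel. The argument is an instance of the two-level principle,
as implemented in \cite{HLS}. For $\psi\in\Aut(\kC)$, let us call \emph{partial lift} of $\psi$ an order preserving map
$\Psi\co C\to\hC$ such that $\pi\Psi=\psi|_C$.

\begin{lemma}\label{partial}
Partial lifts of $\psi$ exist, and $K$ acts simply transitively on them.
\end{lemma}

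\begin{proof}
Let $v$ and $w$ be adjacent in $C_P(S)$, with common ridge $\s$. A partial lift must send $w$ to the facet over $\psi(w)$
which contains the face of $\Psi(v)$ over $\psi(\s)$. By (i) of Proposition~\ref{links}, there is exactly one such facet.
So a partial lift is determined by its value at one facet $v_0$. Moreover, $K$ acts simply transitively on the facets
over $\psi(v_0)$. This proves the second claim.

For the first one, choose $\Psi(v_0)$ and extend $\Psi$ along the paths of $C_P(S)$ by the above rule. Suppose that
all facets of a closed path contain a multicurve $\rho$ with $d-2$ curves. Their lifts then contain one and the same
simplex over $\psi(\rho)$ and, by (i) of Proposition~\ref{links}, the lifted path is closed. By (iv) of
Theorem~\ref{discrete}, $\Psi$ is thus well defined on facets. For any $\s\in C$, choose a facet $v\supseteq\s$ and let
$\Psi(\s)$ be the face of $\Psi(v)$ over $\psi(\s)$. This does not depend on $v$, because the facets containing $\s$
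span a connected subgraph of $C_P(S)$.
\end{proof}

Fix a partial lift $\Psi$ and let $\theta$ be the automorphism of $\kG$ given by conjugation by $\psi$ (cf.\ Theorem~B).
For $\gamma\in\G$ and $u\in\hG$ over $\theta(\gamma)$, the map $u^{-1}\Psi\gamma$ is again a partial lift of $\psi$.
By Lemma~\ref{partial}, there is then a unique $\hat\theta(\gamma)\in\hG$ over $\theta(\gamma)$ such that
$\Psi\gamma=\hat\theta(\gamma)\Psi$. By uniqueness, $\hat\theta\co\G\to\hG$ is a homomorphism. Since $\hG$ is the full
profinite completion, $\hat\theta$ extends continuously to $\hG$. For $\s\in C$, the group $\hat\theta(\ol{\G_\s})$
fixes $\Psi(\s)$. So the formula $u\s\mapsto\hat\theta(u)\Psi(\s)$ defines a continuous order preserving map
$\hC\to\hC$ which lifts $\psi$.

By Lemma~\ref{partial} and density, a continuous order preserving lift of the identity is an element of $K$.
Applying this to the two composites of lifts of $\psi$ and $\psi^{-1}$, we see that these lifts are automorphisms,
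and that they are unique up to $K$.\qed

\subsection{Proof of (ii) of Theorem~C}
A pants decomposition of $S$ has at least three pairs of pants. Deleting two curves which join three distinct pairs
of pants in a row, we get a multicurve $\rho$ with $d-2$ curves such that one component $Y$ of $S\ssm\rho$ is a
five-punctured sphere. We have $\Lk(\rho)=\hC(Y)$ both in $\hC$ and in $\kC$. By Theorem~B, applied to $Y$, there holds
$\Aut(\hC(Y))/\hG(Y)=\Out^\ast(\hG(Y))$. We need the following result (cf.\ Theorem~A in \cite{B3}, where the
isomorphism is the restriction map $\mu_{S,Y}$).

\begin{theorem}[Boggi]\label{boggiGT}
Every class in $\Out^\ast(\kG(S))$ has a representative which fixes $\rho$. Its action on $\Lk(\rho)$ defines an
isomorphism $\Out^\ast(\kG(S))\to\Out^\ast(\hG(Y))\cong\GT$.
\end{theorem}

In \cite{B3}, this is stated for the automorphisms which preserve the procyclic subgroups generated by Dehn twists.
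As $Z(S)$ is trivial, they are the elements of $\Aut^\ast(\kG(S))$ (cf.\ the introduction of \cite{BF2}).
The identification with $\GT$ in genus $0$ goes back to Harbater and Schneps (cf.\ \cite{HS}).

Let $A\subseteq\Aut(\hC)$ be the group of lifts of automorphisms of $\kC$. It contains $\hG^\pm$.
By (i) of Theorem~C, Theorem~B and Theorem~\ref{boggiGT}, we have:
\[A/\hG\cong\Aut(\kC)/\kG\cong\Out^\ast(\kG)\cong\GT.\]
So it is enough to show that every $\phi\in\Aut(\hC)$ belongs to $A$.

The link of $\phi(\rho)$ is isomorphic to $\hC(Y)$, hence not bipartite. By Proposition~\ref{links}, there is an
isomorphism $\iota\co\Lk(\phi(\rho))\to\hC(Y)$ which matches leaves with leaves. Then $\iota\phi$ is an automorphism of
$\hC(Y)$. By Theorem~\ref{boggiGT}, there is an automorphism of $\kC$ which fixes $\rho$ and acts on $\hC(Y)$ as
$y\iota\phi$, for some $y\in\hG(Y)$. Let $\phi_0\in A$ be its lift which fixes $\rho$. The restriction of
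$\phi\phi_0^{-1}$ to $\Lk(\rho)$ is $\iota^{-1}y^{-1}$, and so it maps leaves onto leaves. In particular,
$\phi\phi_0^{-1}$ maps the discrete leaf of the link of a discrete ridge containing $\rho$ onto a leaf.
By Proposition~\ref{criterion}, $\phi\phi_0^{-1}\in\hG^\pm$. Therefore, $\phi\in A$.\qed

\begin{thebibliography}{99}
\bibitem{Ar} J. Aramayona, \emph{Simplicial embeddings between pants graphs}, Geom. Dedicata \textbf{144} (2010), 115--128.
\bibitem{As} M. Asada, \emph{The faithfulness of the monodromy representations associated with certain families of algebraic curves}, J. Pure Appl. Algebra \textbf{159} (2001), 123--147.
\bibitem{B1} M. Boggi, \emph{The congruence subgroup property for the hyperelliptic modular group: the open surface case}, Hiroshima Math. J. \textbf{39} (2009), 351--362.
\bibitem{B2} M. Boggi, \emph{On the procongruence completion of the Teichm\"uller modular group}, Trans. Amer. Math. Soc. \textbf{366} (2014), 5185--5221.
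\bibitem{B3} M. Boggi, \emph{Automorphisms of profinite mapping class groups}, arXiv:2011.15075.
\bibitem{BF1} M. Boggi, L. Funar, \emph{Automorphisms of procongruence curve and pants complexes}, J. Topol. \textbf{16} (2023), arXiv:2004.04135.
\bibitem{BF2} M. Boggi, L. Funar, \emph{Automorphisms of the procongruence pants complex}, arXiv:2311.17025.
\bibitem{BL} M. Boggi, P. Lochak, \emph{Profinite complexes of curves, their automorphisms and anabelian properties of moduli stacks of curves}, arXiv:0706.0859.
\bibitem{FM} B. Farb, D. Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.
\bibitem{F} H. Furusho, \emph{Pentagon and hexagon equations}, Ann. of Math. \textbf{171} (2010), 545--556.
\bibitem{HS} D. Harbater, L. Schneps, \emph{Fundamental groups of moduli and the Grothendieck-Teichm\"uller group}, Trans. Amer. Math. Soc. \textbf{352} (2000), 3117--3148.
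\bibitem{HLS} A. Hatcher, P. Lochak, L. Schneps, \emph{On the Teichm\"uller tower of mapping class groups}, J. Reine Angew. Math. \textbf{521} (2000), 1--24.
\bibitem{I} N. V. Ivanov, \emph{Automorphisms of complexes of curves and of Teichm\"uller spaces}, Internat. Math. Res. Notices (1997), no. 14, 651--666.
\bibitem{K} M. Korkmaz, \emph{Automorphisms of complexes of curves on punctured spheres and on punctured tori}, Topology Appl. \textbf{95} (1999), 85--111.
\bibitem{L1} P. Lochak, \emph{On procongruence curve complexes and their automorphisms}, Algebra i Analiz \textbf{35} (2023), no. 3, 57--137.
\bibitem{L2} P. Lochak, \emph{Automorphisms of profinite and procongruence curve complexes and the Grothendieck-Teichm\"uller group}, Algebra i Analiz \textbf{37} (2025), no. 2.
\bibitem{Luo} F. Luo, \emph{Automorphisms of the complex of curves}, Topology \textbf{39} (2000), 283--298.
\bibitem{M} D. Margalit, \emph{Automorphisms of the pants complex}, Duke Math. J. \textbf{121} (2004), 457--479.
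\bibitem{RZ} L. Ribes, P. Zalesskii, \emph{Profinite groups}, 2nd ed., Springer, 2010.
\end{thebibliography}

\end{document}
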